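\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand\cB{\mathcal{B}}
\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}
\renewcommand\AA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\GG{\mathbb{G}}
\newcommand\HH{\mathbb{H}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\rH{\mathrm{H}}
\newcommand\fa{\mathfrak{a}}

\DeclareMathOperator{\Spec}{Spec}
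\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ini}{in}

\title{Smoothings of toric varieties beyond toric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth ample hypersurface in $\PP^m\times\PP^n$ degenerates to a normal toric variety if and only if it is rationally connected. We also show that a conic bundle over $\PP^2$ with general discriminant, of any degree, is birational to a smoothing of a Gorenstein toric threefold. As an application, we obtain smoothings of toric varieties that are not birational to any log Calabi--Yau pair. No birational model of these varieties can be reached by deforming a toric pair, or has a toric test configuration.
\end{abstract}

\maketitle

\section{Introduction}

A degeneration to a normal toric variety turns many questions about a projective variety into questions about a polytope. Such degenerations underlie the approach to the classification of Fano varieties through Mirror Symmetry. One would therefore like to know which varieties are smoothings of toric varieties.

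Altmann \cite{Alt95} and Mavlyutov \cite{Mav09} deform a toric variety $X_0$ by embedding it in a larger one and perturbing the equations. Petracci \cite{Pet21} shows that, under suitable hypotheses, the toric boundary $\partial X_0$ deforms as well, and that this applies to Ilten's families attached to mutations \cite{Ilt12}. Deformations of toric pairs have been studied further in \cite{Fil26,Wue26}. They can only produce varieties with an anticanonical divisor. The other main source of toric degenerations is the theory of SAGBI bases and Newton--Okounkov bodies \cite{CHV96,And13}. We will see that, when the limit is normal, it can only apply to varieties that are birational to varieties of Fano type.

In this article we show that deformations of toric varieties reach much further. They include Mori fibre spaces that are twisted arbitrarily strongly over their base. Throughout, toric varieties are \emph{normal}. We say that a smooth projective variety $X$ \emph{degenerates to} $X_0$, or is a \emph{smoothing} of $X_0$, if $X$ and $X_0$ are two fibres of a flat projective morphism onto a smooth connected curve.

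\subsection{Hypersurfaces in a product of two projective spaces}

Toric degenerations of complete intersections have been constructed by Ilten--Lewis--Przyjalkowski \cite{ILP13}, Doran--Harder \cite{DH16} and Coates--Kasprzyk--Prince \cite{CKP19}. These constructions distribute the boundary divisors of the ambient toric variety among the equations. For a hypersurface of bidegree $(a,d)$ in $\PP^m\times\PP^n$ this forces $a\le m+1$ and $d\le n+1$, which leaves finitely many families in each dimension. Our first result settles the question for all bidegrees.

\begin{theorem}\label{thm:A}
Let $X\subseteq\PP^m\times\PP^n$ be a smooth hypersurface of bidegree $(a,d)$, where $m,n,a,d\ge1$. The following are equivalent:
\begin{enumerate}
\item $X$ degenerates to a toric variety;
\item $a\le m$ or $d\le n$;
\item $X$ is rationally connected.
\end{enumerate}
(The toric variety is described in Theorem~\ref{thm:hypersurfaces}.)
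\end{theorem}

The proof begins with a re-embedding in the spirit of \cite{Alt95,Mav09}. This moves the whole of the twisting $a$ into the blow-up of a complete intersection of type $(a,a)$ in $\PP^m$. The obvious monomial limit of this blow-up is not normal. We find a special complete intersection for which the initial ideals of all powers can be computed by induction on $m$, and they define a normal toric variety (Theorem~\ref{thm:rees}).

\subsection{Conic bundles}

Theorem~\ref{thm:A} covers the conic bundles of bidegree $(a,2)$ in $\PP^2\times\PP^2$, whose discriminants are special plane curves when $a$ is large. A different argument treats general discriminants.

\begin{theorem}\label{thm:B}
Let $\Delta\subseteq\PP^2$ be a general curve of degree $d\ge4$. Every conic bundle over $\PP^2$ with discriminant $\Delta$ is birational to a smooth conic bundle which degenerates to a Gorenstein toric threefold. (Theorem~\ref{thm:conic} is the version in families.)
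\end{theorem}

For $d\le3$ these conic bundles are rational, so there is nothing to prove.

\subsection{Birational constraints}

The next theorem bounds what each kind of toric degeneration can achieve. Part (1) is elementary and is included for comparison.

\begin{theorem}\label{thm:C}
Let $X$ be a normal projective variety.
\begin{enumerate}
\item If $X$ is a fibre of a deformation of a projective toric pair over a smooth connected curve, then $|-K_X|\ne\emptyset$.
\item If $X$ has an ample test configuration with toric central fibre, then $X$ is birational to a variety of Fano type.
\item If $X$ is smooth and degenerates to a toric variety, then $X$ is birational either to a Mori fibre space over a base of positive dimension, or to a canonical Fano variety $X'$ with a $\QQ$-Gorenstein degeneration to a toric Fano variety. In the second case $|-K_{X'}|\neq\emptyset$.
\end{enumerate}
\end{theorem}

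By \cite{And13}, part (2) applies whenever the value semigroup of an ample line bundle on $X$, with respect to a flag, is finitely generated and saturated.

Koll\'ar \cite{Kol17} proved that a general conic bundle over $\PP^2$ with discriminant of degree at least $19$ has no normal projective model on which a positive multiple of $-K$ is effective. Okada \cite{Oka14} proved that a general Fano threefold $X_{12,14}\subseteq\PP(2,3,4,5,6,7)$ is birationally rigid. These results give the following.

\begin{corollary}\label{cor:D}
\begin{enumerate}
\item There are smoothings of Gorenstein toric threefolds that are not birational to any log Calabi--Yau pair. None of their normal projective models is a fibre of a deformation of a toric pair, or has a toric test configuration.
\item There is a rationally connected threefold none of whose smooth projective models degenerates to a toric variety.
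\end{enumerate}
\end{corollary}

We know of no earlier example as in (1). Part (2) shows that Theorem~\ref{thm:A} does not extend to all rationally connected varieties, even birationally. We do not obtain a general criterion. In particular we leave open the cases of three or more factors in Theorem~\ref{thm:A} and of special discriminants in Theorem~\ref{thm:B}.

\subsection{Outline of the article}

Two elementary lemmas are collected in \S\ref{sec:prelim}. The computation of initial ideals occupies \S\ref{sec:rees}, and Theorem~\ref{thm:A} is deduced from it in \S\ref{sec:hypersurfaces}. Theorem~\ref{thm:B} is proved in \S\ref{sec:conic}. Theorem~\ref{thm:C} and Corollary~\ref{cor:D} are proved in \S\ref{sec:birational}.

\subsection{Notation and conventions}

We work over the complex numbers, and $\NN=\{0,1,2,\dots\}$. For a coherent sheaf $\cG$ we set $\PP(\cG)=\Proj\Sym\cG$. A \emph{toric ring} is a normal affine semigroup ring. Polarisations are ample $\QQ$-line bundles. A projective variety $X$ is \emph{of Fano type} if there is a klt pair $(X,B)$ with $-(K_X+B)$ ample. A \emph{log Calabi--Yau pair} is a normal projective pair $(X,B)$ with $B\ge0$ and $K_X+B\sim_\QQ0$. For singularities of pairs we follow \cite{KM98}.

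\section{Preliminaries on limits and toric rings}\label{sec:prelim}

\subsection{Limits of a family}

Our degenerations are made in several steps, which we compose inside a Hilbert scheme.

\begin{definition}
Let $(\cY,L)\to B$ be a flat family of polarised projective schemes over an irreducible variety. For $k$ sufficiently divisible, consider the embeddings of all fibres given by all bases of sections of $L^k$. Let $H_k$ be the closure of this set in the Hilbert scheme; it is irreducible. A polarised scheme $(Z,L_Z)$ is a \emph{limit} of the family if its embeddings by $|L_Z^k|$ lie in $H_k$ for all sufficiently divisible $k$.
\end{definition}

\begin{lemma}\label{lem:limits}
\begin{enumerate}
\item In a flat polarised family over a smooth connected curve, if all but finitely many fibres are limits of $\cY\to B$, then all fibres are.
\item Every smooth fibre of $\cY\to B$ degenerates to every limit.
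\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\CC$ is uncountable, there is a $k_0$ such that infinitely many fibres lie in $H_k$ for all multiples $k$ of $k_0$. For $k$ sufficiently divisible, lying in $H_k$ is a closed condition on the curve. (2) Join the two points of $H_k$ by an irreducible curve and normalise it.
\end{proof}

\subsection{Binomial hypersurfaces}

The following construction is familiar from Nakajima's description of toric complete intersections \cite{Nak85}.

\begin{lemma}\label{lem:binomial}
Let $A=\CC[\sigma^\vee\cap M]$ be a toric ring, let $\chi^w\in A$ be a monomial and let $d\ge1$. Then $A[x_1,\dots,x_d]/(x_1\cdots x_d-\chi^w)$ is a toric ring.
\end{lemma}

\begin{proof}
The quotient is a free $A$-module on the monomials $x^\alpha$ with $\min_i\alpha_i=0$. So it is the semigroup ring of the set of classes
\[
(v,\alpha)\in(M\oplus\ZZ^d)/\ZZ(-w,1,\dots,1)
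\]
such that $v+(\min_i\alpha_i)w\in\sigma^\vee$. Since $w\in\sigma^\vee$, this condition says that $v+\alpha_iw\in\sigma^\vee$ for every $i$. It therefore defines a rational polyhedral cone.
\end{proof}

\section{Degenerations of a Rees algebra}\label{sec:rees}

\begin{notation}\label{not:f}
Fix integers $a>m\ge1$ and set $b=a-m+1$. Define forms $f_i\in\CC[u_i,\dots,u_m]$ of degree $a-i$ by
\[
f_{m-1}=u_m^{b},\qquad f_i=u_if_{i+1}+u_{i+1}^{a-i}\quad(0\le i\le m-2).
\]
Then $u_i$ does not divide $f_i$. Put
\[
f=f_0,\qquad I=(u_0^a,f),\qquad R=\bigoplus_{k\in\NN}I^kT^k\subseteq\CC[u_0,\dots,u_m,T].
\]
We write $\ini$ for initial ideals in the lexicographic order with $u_0>\dots>u_m$, and we set $\ini(R)=\bigoplus_k\ini(I^k)T^k$.
\end{notation}

\begin{theorem}\label{thm:rees}
The algebra $\ini(R)$ is finitely generated, and $\ini(R)[u_j^{-1}]$ is a toric ring for each $j=0,\dots,m$.
\end{theorem}

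\begin{example}
For $m=2$ we have $f=u_0u_2^{a-1}+u_1^a$. The ideal $I$ defines a curvilinear scheme of length $a^2$ supported at $[0:0:1]$. On the chart $u_2=1$ the ideal $\ini(I^k)$ becomes $(u_0,u_1^{a^2})^k$.
\end{example}

The induction requires a larger class of ideals. For $0\le i\le m-1$ and integers $N\ge2$ and $c$, set
\[
\fa_i(N,c)=\big(u_i^jf_i^l \;\big|\; j,l\in\NN,\ j+Nl\ge c\big)\subseteq\CC[u_i,\dots,u_m].
\]
Thus $I^k=\fa_0(a,ak)$.

\begin{lemma}\label{lem:step}
Let $0\le i\le m-2$ and $e=a-i$. For $r\in\NN$ put $p(r)=\max\{0,c-Nr\}$. The ideal of top-degree forms of $\fa_i(N,c)$ with respect to the variable $u_i$ is
\[
\bigoplus_{r\in\NN}\ u_i^r\,u_{i+1}^{e\,p(r)}\,\fa_{i+1}\big(e(N-1),\ e(c-r-p(r))\big).
\]
\end{lemma}

\begin{proof}
Write $z=u_i$, $h=f_{i+1}$ and $F=u_{i+1}^e$, so that $f_i=zh+F$. The forms $h$ and $F$ are coprime of positive degree. Hence they are algebraically independent, and $\CC[u_{i+1},\dots,u_m]$ is free over $\CC[h,F]$. We may therefore compute top-degree forms in the polynomial ring $\CC[z,h,F]$ and then extend scalars.

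Give the symbols $z,F,h,f_i$ the weights $1,1,0,N$. Since $F=f_i-zh$, the ideal in question is spanned over $\CC$ by the products $z^\alpha F^jh^\beta f_i^l$ of weight at least $c$. Replacing a factor $zh$ by $f_i-F$ does not lower the weight. So the products with $\min\{\alpha,\beta\}=0$ already span it.

The top-degree form of such a product is $z^rF^jh^s$, where $r=\alpha+l$ and $s=\beta+l$. This monomial determines the product, because $l=\min\{r,s\}$. No cancellation can occur, and the ideal of top-degree forms is spanned by the monomials $z^rF^jh^s$ with
\[
r+j+(N-1)\min\{r,s\}\ge c.
\]
This inequality is equivalent to the two conditions $j\ge p(r)$ and $j+(N-1)s\ge c-r$. So the coefficient of $z^r$ is $F^{p(r)}$ times the ideal generated by the $F^{j'}h^s$ with $j'+(N-1)s\ge c-r-p(r)$. Substituting $F=u_{i+1}^e$ gives the claim.
\end{proof}

For $\gamma=(\gamma_i,\dots,\gamma_m)\in\NN^{m-i+1}$ set $\bar\gamma=(\gamma_i,\dots,\gamma_{m-1},\lfloor\gamma_m/b\rfloor)$.

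\begin{lemma}\label{lem:cone}
For every $i$ and every $N\ge2$ there is a finite set $\cL$ of linear forms, with non-negative rational coefficients, such that
\[
u^\gamma\in\ini\fa_i(N,c)\quad\Longleftrightarrow\quad\ell(\bar\gamma)\ge c\ \text{ for all }\ell\in\cL,
\]
for all $\gamma$ and all $c\in\ZZ$. Moreover each $\ell\in\cL$ has the following properties:
\begin{enumerate}
\item[(i)] its first coefficient is at least $1$;
\item[(ii)] if its last coefficient is non-zero, then all its coefficients are positive.
\end{enumerate}
\end{lemma}

\begin{proof}
We use descending induction on $i$. For $i=m-1$ the ideal is monomial, and $\cL=\{\gamma_{m-1}+N\bar\gamma_m\}$.

Let $i\le m-2$ and $e=a-i$. Let $\cL'$ be the set attached to $i+1$ and to $e(N-1)\ge2$. Write $\gamma=(r,\gamma')$, and denote by $\kappa\ge1$ the first coefficient of $\ell'\in\cL'$. The lexicographic initial ideal is obtained by first taking top-degree forms in $u_i$. So Lemma~\ref{lem:step} shows that $u^\gamma\in\ini\fa_i(N,c)$ if and only if $p=p(r)$ satisfies
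\[
\gamma_{i+1}\ge ep\qquad\text{and}\qquad \ell'(\bar\gamma')-\kappa ep\ge e(c-r-p)\quad\text{for all }\ell'\in\cL'.
\]
The second inequality reads $\ell'(\bar\gamma')/e\ge c-r+(\kappa-1)p$. Both conditions therefore become stronger as $p$ grows. They hold for $p=\max\{0,c-Nr\}$ if and only if they hold for $p=0$ and for $p=c-Nr$. Solving for $c$, we see that $\cL$ may be taken to consist of
\[
N\gamma_i+\frac{\gamma_{i+1}}e,\qquad
\gamma_i+\frac{\ell'}e,\qquad
\frac{1+(\kappa-1)N}{\kappa}\,\gamma_i+\frac{\ell'}{\kappa e}\qquad(\ell'\in\cL').
\]
Property (i) is clear. The first form does not involve $\bar\gamma_m$, and the others inherit (ii) from $\ell'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rees}]
By Lemma~\ref{lem:cone}, $\ini(R)$ is spanned by the monomials $u^\gamma T^k$ such that $\ell(\bar\gamma)\ge ak$ for all $\ell$ in a finite set $\cL$. Those with $b\mid\gamma_m$ are the lattice points of a rational polyhedral cone. All others arise from these by multiplying by powers of $u_m$. This proves finite generation.

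Inverting $u_j$ removes the condition $\gamma_j\ge0$ and all inequalities that involve $\bar\gamma_j$. By (ii), none of the remaining inequalities involves $\lfloor\gamma_m/b\rfloor$. They are thus homogeneous and linear in $(\gamma,k)$, and they define a saturated semigroup.
\end{proof}

\section{Degenerations of hypersurfaces}\label{sec:hypersurfaces}

Let $a\ge1$ and $1\le d\le n$. If $a>m$, take $f$ and $R$ as in Notation~\ref{not:f}. If $a\le m$, take $f=u_1\cdots u_a$ and define $I$ and $R$ by the same formulas. In both cases $u_0^a$ and $f$ are coprime, so
\[
R\simeq\CC[u_0,\dots,u_m,y_0,y_1]/(u_0^ay_1-fy_0),\qquad y_0=u_0^aT,\quad y_1=fT.
\]
If $a\le m$, then $R=\ini(R)$ is a toric ring by Lemma~\ref{lem:binomial}. Hence the conclusion of Theorem~\ref{thm:rees} holds for all $a$.

Introduce variables $x_1,\dots,x_n$ and the bigrading
\[
\deg u_j=(1,0),\qquad\deg x_1=(a,1),\qquad\deg y_0=\deg y_1=\deg x_i=(0,1)\quad(i\ge2).
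\]
A finitely generated bigraded $\CC[u]$-algebra as below gives a graded sheaf of algebras on $\PP^m$. We call its relative $\Proj$ the \emph{associated scheme}. We polarise all associated schemes by one bidegree $(q,1)$ with $q\gg0$.

\begin{theorem}\label{thm:hypersurfaces}
The scheme $X_0$ associated with
\begin{equation}\label{eq:X0}
\ini(R)[x_1,\dots,x_n]\big/\big(x_1\cdots x_d-u_0^ay_0^d\big)
\end{equation}
is a toric variety. It is a limit of the family of hypersurfaces of bidegree $(a,d)$ in $\PP^m\times\PP^n$.
\end{theorem}

\begin{example}
Consider the pencils of cubic surfaces of bidegree $(a,3)$ in $\PP^1\times\PP^3$. Here $f=u_1^a$, and over $\PP^1$ we may write $y_0=u_0^ay$ and $y_1=u_1^ay$ with $\deg y=(-a,1)$. So $X_0$ is the hypersurface
\[
x_1x_2x_3=u_0^{4a}y^3
\]
in the $\PP^3$-bundle over $\PP^1$ with fibre coordinates $x_1,x_2,x_3,y$. The section $u_0u_1y$ cuts out the toric boundary. For $a\ge3$ it does not extend to the smoothing.
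\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:hypersurfaces}]
Consider the family over $\AA^1=\Spec\CC[t]$ given by the bihomogeneous equations
\[
t\,x_1=u_0^ay_1-fy_0,\qquad x_1x_2\cdots x_d=u_0^ay_0^d .
\]
They form a regular sequence for every value of $t$, so the family is flat. For $t\ne0$ we eliminate $x_1$ and get a hypersurface of bidegree $(a,d)$ in $\PP^m\times\PP^n$, where $\PP^n$ has coordinates $y_0,y_1,x_2,\dots,x_n$. By Lemma~\ref{lem:limits}, the scheme $X_1$ associated with
\[
R[x_1,\dots,x_n]/(x_1\cdots x_d-u_0^ay_0^d)
\]
is a limit.

Since $\ini(R)$ is finitely generated, it is the initial algebra of $R$ for some integral weight on the $u_j$ \cite{CHV96}. This gives a flat finitely generated bigraded $\CC[t]$-algebra $\tilde R\subseteq\CC[t,u,T]$ with special fibre $\ini(R)$. Its other fibres are obtained from $R$ by rescaling the $u_j$, and it contains the monomial $y_0$. The algebra
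\[
\tilde R[x_1,\dots,x_n]/(x_1\cdots x_d-u_0^ay_0^d)
\]
is free over $\tilde R$, hence flat over $\CC[t]$. The associated schemes are isomorphic to $X_1$ for $t\neq0$, as one sees by rescaling $x_1$. For $t=0$ we get $X_0$. So $X_0$ is a limit too.

By Theorem~\ref{thm:rees} and Lemma~\ref{lem:binomial}, the ring \eqref{eq:X0} becomes a toric ring after inverting any $u_j$. It is free over $\ini(R)$, so it embeds in these localisations and is an affine semigroup ring. The charts of $X_0$ are given by degree zero parts of further monomial localisations. They are normal, so $X_0$ is a toric variety.
\end{proof}

\begin{remark}
The argument does not use that $x_2,\dots,x_n$ have weight one. It applies unchanged to hypersurfaces of bidegree $(a,d)$ in $\PP^m\times\PP(1,1,w_2,\dots,w_n)$, provided that $d-1$ is the sum of some of the $w_i$. The weights $(1,1,1,2)$ with $d=4$ and $(1,1,2,3)$ with $d=6$ give del Pezzo fibrations of degree $2$ and $1$ over $\PP^m$, with arbitrary $a$.
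\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Assume (2); by symmetry we may suppose that $d\le n$. Then (1) follows from Theorem~\ref{thm:hypersurfaces} and Lemma~\ref{lem:limits}. The general fibre of $X\to\PP^m$ is a point or a Fano hypersurface, so (3) holds by \cite{GHS03}.

If (2) fails, then $K_X$ is effective, so (3) fails. Suppose that $X$ nevertheless degenerates to a toric variety $X_0$, with relative polarisation $L$. On a normal variety the number $K\cdot L^{\dim X-1}$ is determined by the Hilbert polynomial. It is negative on $X_0$, because $-K_{X_0}\sim\partial X_0$, and non-negative on $X$. This contradiction shows that (1) fails.
\end{proof}

\section{Degenerations of conic bundles}\label{sec:conic}

A conic bundle over $\PP^2$ with smooth discriminant $\Delta$ has smooth total space. The components of its singular fibres define a class $\eta\in\rH^1(\Delta,\ZZ/2)$. By \cite{AM72}, the pair $(\Delta,\eta)$ determines the Brauer class of the generic fibre. It therefore determines the conic bundle up to birational equivalence over $\PP^2$.

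Let $\mathcal R_d$ be the space of pairs $(\Delta,\eta)$ with $\Delta$ a smooth plane curve of degree $d$ and $\eta\ne0$. It is finite and \'etale over the space of smooth plane curves.

\begin{theorem}\label{thm:conic}
Let $d\ge4$. For every irreducible component of $\mathcal R_d$ there is a family of conic bundles over $\PP^2$, with irreducible base, such that:
\begin{enumerate}
\item the pairs $(\Delta,\eta)$ of its general members fill a dense open subset of that component;
\item it has a Gorenstein toric threefold as a limit.
\end{enumerate}
\end{theorem}

The family will be the deformation space of a rational nodal conic bundle. We make this space smooth by choosing an auxiliary function of large degree. This is in the spirit of de Jong's use of elementary transformations to kill obstructions \cite{dJ04}.

\begin{notation}\label{not:conic}
Let $p_0,p_1,p_2$ be the coordinate points of $\PP^2$, and let $\delta\in\{1,2\}$. Choose an irreducible curve $\Delta_1=\{f=0\}$ of degree $d$ whose singular points are nodes at the points of $P=\{p_1,\dots,p_\delta\}$. Choose it to pass through $p_0$, transversally to the line $u_1=0$. Let $\nu\colon\tilde\Delta\to\Delta_1$ be the normalisation.

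For $N\gg0$, choose a rational function $\varphi$ on $\tilde\Delta$ with polar divisor $Np_0$, which takes different values on the two branches of each node. Identify $\cO_{\PP^2}^{\oplus3}$ with the sheaf of polynomials of degree at most $2$ in a coordinate $z$ on $\PP^1$. Evaluation at $z=\varphi$ gives an exact sequence
\begin{equation}\label{eq:G}
0\longrightarrow\cG\longrightarrow\cO_{\PP^2}^{\oplus3}\longrightarrow\nu_*\cO_{\tilde\Delta}(2Np_0)\longrightarrow0 .
\end{equation}
Indeed, the last sheaf is generated by $\varphi^2$ at $p_0$, by $1$ and $\varphi$ at the nodes, and by $1$ elsewhere. Let $X_1$ be the closure of the image of the induced rational map $\PP^2\times\PP^1\dashrightarrow\PP(\cG)$.
\end{notation}

The sheaf $\cG$ is locally free of rank $3$, with $\det\cG=\cO(-d)$. By \eqref{eq:G},
\begin{equation}\label{eq:H2}
\rH^2(\PP^2,\cG)\simeq\rH^1(\tilde\Delta,\cO(2Np_0))=0 .
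\end{equation}

In local computations we use the analytic topology and extend functions from branches of $\Delta_1$ to the plane. Near $p_0$ we write $\psi=1/\varphi$. Near a node we write $f=xy$, and $\varphi_1,\varphi_2$ denote $\varphi$ on the branches $x=0$ and $y=0$. Along $\Delta_1$, a local basis $A,B,C$ of $\cG$ is:
\begin{itemize}
\item $(z-\varphi)^2,\ z-\varphi,\ f$ at a smooth point other than $p_0$;
\item $(\psi z-1)^2,\ (\psi z-1)z,\ fz^2$ at $p_0$;
\item $y(z-\varphi_1)^2,\ (z-\varphi_1)(z-\varphi_2),\ x(z-\varphi_2)^2$ at a node.
\end{itemize}
In each case $X_1$ has equation $AC=fB^2$. Thus $X_1$ is a conic bundle with discriminant $\Delta_1$ and no double lines. It is defined by the section $Q\in\rH^0(\Sym^2\cG\otimes\cO(d))$ equal to $f$ times the equation of the Veronese conic.

\begin{lemma}\label{lem:deform}
There is a smooth irreducible family of conic bundles that contains $X_1$ and whose discriminants dominate $|\cO_{\PP^2}(d)|$. For a member near $X_1$ with smooth discriminant, $\eta$ is Poincar\'e dual to the sum of the $\delta$ vanishing cycles.
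\end{lemma}

\begin{proof}
First order deformations and obstructions of the pair $(\cG,Q)$ lie in the groups $\HH^1$ and $\HH^2$ of the complex
\[
\mathcal{E}nd\,\cG\longrightarrow\Sym^2\cG\otimes\cO(d),\qquad\xi\mapsto\xi\cdot Q,
\]
placed in degrees $0$ and $1$; compare \cite{BR94}. The partial derivatives $C,-2fB,A$ of $Q$ form a regular sequence. So the kernel consists of Koszul relations, and is isomorphic to $\wedge^2\cG^\vee\otimes\cO(-d)\simeq\cG$. The cokernel is locally $(\cO/f)\cdot B^2$. The derivative of the discriminant identifies it with $\cO_{\Delta_1}(d)$. We obtain an exact sequence
\[
\HH^1\to\rH^0(\cO_{\Delta_1}(d))\to\rH^2(\cG)\to\HH^2\to\rH^1(\cO_{\Delta_1}(d))=0 .
\]
By \eqref{eq:H2}, the algebraic stack of such pairs is smooth at $(\cG,Q)$, and the discriminant map has surjective differential there. A small connected chart of this stack is the required family. We shrink it so that no double lines occur.

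The components of the singular conics then form an \'etale double cover of the total space of the discriminant curves. Over $\Delta_1\setminus P$ this cover has a section, given by the images of the fibres of $\PP^2\times\PP^1\to\PP^2$. Near a node the two sheets are the lines $A=0$ and $C=0$. The section is $C=0$ on the branch $x=0$, and it is $A=0$ on the branch $y=0$. So the monodromy along a loop in a nearby smooth curve is the parity of its intersection with the sum of the vanishing cycles.
\end{proof}

We polarise this family, and those below, by the tautological bundle twisted by $\cO_{\PP^2}(q)$, for one $q\gg0$.

\begin{lemma}\label{lem:conictoric}
The family in Lemma~\ref{lem:deform} has a Gorenstein toric threefold as a limit.
\end{lemma}

\begin{proof}
Let $g$ be a form of degree $d$ that vanishes to order at least $2$ along $P$. Assume that $\{g=0\}$ passes smoothly through $p_0$, transversally to $u_1=0$. Let $Z$ be the subscheme of length $N$ of $\{g=0\}$ supported at $p_0$. Define $X(g)$ as the closure of the image of $\PP^2\times\PP^1$ under the rational map over $\PP^2$ given by
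\[
\cI_Z\,z^2\oplus\cI_Z\cI_P\,z\oplus(g)\subseteq\cO_{\PP^2}^{\oplus3}.
\]
We will specialise $X_1$ to $X(f)$, and then $X(f)$ to $X(u_0^{d-1}u_2)$.

Each of the two families is the closure of the image of $\PP^2\times\PP^1\times\AA^1$ under such a rational map. It is thus flat over $\AA^1$, with special fibre of pure dimension $3$. We use the following observation. Suppose that, locally over $\PP^2$, the family satisfies equations that define an integral threefold for $t=0$. Then this threefold is the special fibre.

\smallskip
\emph{First family.} Replace $\varphi$ by $t\varphi$, and use the sheaf on $\PP^2\times\AA^1$ of polynomials of degree at most $2$ that vanish at $z=t\varphi$. The fibres with $t\ne0$ are isomorphic to $X_1$, and the family is trivial away from $\Delta_1$.

At a smooth point of $\Delta_1$ other than $p_0$, the sheaf has basis $(z-t\varphi)^2,\ z-t\varphi,\ f$. The equation is $AC=fB^2$.

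At $p_0$ put $w=\psi z-t$. Since $(t,\psi)$ is a regular sequence on $\Delta_1\times\AA^1$, the sheaf is generated by $w,zw,f,fz,fz^2$. These are the products of $1,z$ with $w,f,fz$. They embed the blow-up of $\PP^2\times\PP^1\times\AA^1$ along the complete intersection $(f,w)$. Its special fibre is the blow-up along $(f,\psi z)$.

At a node put $w_i=z-t\varphi_i$. We claim that the sheaf is generated by
\[
A=w_1w_2,\qquad U=xw_2,\qquad V=yw_1,\qquad C=xy .
\]
After subtracting a multiple of $A$, a section is linear in $z$. Modulo $(x,y)$ it has two distinct roots in $\CC[t]$, so its leading coefficient lies in $(x,y)$. Subtracting multiples of $U$ and $V$ leaves a function that vanishes on both branches, that is, a multiple of $C$. This proves the claim. The generators satisfy
\[
yU-xV=t(\varphi_1-\varphi_2)C,\qquad AC=UV .
\]
For $t=0$ these equations define a normal integral threefold, by Lemma~\ref{lem:binomial} applied twice.

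In all three cases, setting $t=0$ in the generators gives generators of the sheaf that defines $X(f)$. Hence the special fibre is $X(f)$.

\smallskip
\emph{Second family.} Put $f_t=t^{-1}f(u_0,t^2u_1,tu_2)$. By transversality, $f_0=u_0^{d-1}u_2$ up to a constant, and $X(f_t)\simeq X(f)$ for $t\ne0$. Near $t=0$ the family has the following local descriptions.
\begin{itemize}
\item Away from $P$ and $p_0$, it has equation $AC=f_tB^2$.
\item Near $p_0$, in the coordinates $x=u_1/u_0$ and $y=u_2/u_0$, it is the blow-up of $(f_t,x^Nz)$. The special fibre is $yT_2=x^NzT_1$, where $T_1,T_2$ are the coordinates of the blow-up.
\item Near $p_i\in P$, let $x=u_0/u_i$ and $y$ be the toric coordinates. Write $f_t=\alpha x^2+\beta xy+\gamma y^2$, in such a way that for $t=0$ we have $\beta=\gamma=0$ and $\alpha$ is a monomial. The generators $A=z^2$, $U=xz$, $V=yz$, $C=f_t$ satisfy
\[
yU=xV,\qquad AC=\alpha U^2+\beta UV+\gamma V^2 .
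\]
\end{itemize}
For $t=0$, Lemma~\ref{lem:binomial} shows that each of these models is a normal integral threefold. Each is a local complete intersection. So the special fibre is $X(f_0)$, and it is normal and Gorenstein. It is defined by monomials, so the torus of $\PP^2\times\PP^1$ acts on it with a dense orbit. It is a limit by Lemma~\ref{lem:limits}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conic}]
By Lemmas~\ref{lem:deform} and~\ref{lem:conictoric}, it remains to see that the choices $\delta=1,2$ reach every component of $\mathcal R_d$. These components are the monodromy orbits on $\rH^1(\Delta,\ZZ/2)\setminus\{0\}$.

By Beauville \cite{Bea86}, the monodromy group modulo $2$ is the full symplectic group if $d$ is even. If $d$ is odd, it is the orthogonal group of a quadratic refinement $\theta$ of the intersection form, and $\theta=1$ on vanishing cycles. By Witt's theorem there is one orbit in the first case. In the second case there are two, distinguished by $\theta$.

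Since $\Delta_1$ is irreducible, its vanishing cycles are linearly independent modulo $2$. For $\delta=1$ we get $\eta\ne0$, with $\theta(\eta)=1$ if $d$ is odd. For $\delta=2$ the two cycles are disjoint, so we get $\eta\ne0$, with $\theta(\eta)=0$ if $d$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $\eta=0$, the conic bundle is birational to $\PP^2\times\PP^1$. The pairs that occur in Theorem~\ref{thm:conic} contain a dense open subset of $\mathcal R_d$. By finiteness, this subset contains all pairs $(\Delta,\eta)$ with $\Delta$ general and $\eta\ne0$. We conclude by Lemma~\ref{lem:limits}.
\end{proof}

\section{Birational geometry of deformations of toric varieties}\label{sec:birational}

To prove Theorem~\ref{thm:C} we first reduce to $\QQ$-Gorenstein families. The following statement is an analogue of the P-resolutions of Koll\'ar and Shepherd-Barron \cite{KSB88}. Related results on deformations of klt singularities are due to Sato and Takagi \cite{ST23}.

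\begin{theorem}\label{thm:small}
Let $\cX\to C$ be a flat projective morphism onto a smooth curve, whose fibre $X_0$ over $0\in C$ is toric. After shrinking $C$ around $0$, there is a small projective birational morphism $\cY\to\cX$ such that $K_\cY$ is $\QQ$-Cartier and ample over $\cX$, the pair $(\cY,Y_0)$ is plt, and the central fibre $Y_0$ is toric. The rays of its fan belong to a finite set that depends only on $X_0$.
\end{theorem}

Let $V$ be a projective toric variety. Choose an effective ample divisor $H$ with support $\partial V$, and set $B=\partial V-\epsilon_0H$ for a small rational $\epsilon_0>0$. Then $(V,B)$ is klt. We write $a(E)$ for log discrepancies with respect to this pair.

\begin{lemma}\label{lem:toriccriterion}
Let $V'$ be a normal projective variety birational to $V$.
\begin{enumerate}
\item The exceptional divisors $E$ over $V$ with $a(E)\le1$ are toric and finite in number.
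\item If every prime divisor on $V'$ is a divisor on $V$ or a toric divisor over $V$, then $V'$ is toric.
\item Let $g\colon V'\to V$ be a birational morphism, and let $\Gamma\ge0$ be a $g$-exceptional $\QQ$-divisor with $K_{V'}+\Gamma$ nef over $V$. Then $a(E)\le1-\operatorname{coeff}_E\Gamma$ for every $g$-exceptional divisor $E$, and $V'$ is toric.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The centre of $E$ lies in $\partial V$. So the log discrepancy of $E$ for $(V,\partial V)$ is a non-negative integer smaller than $a(E)$. It is therefore zero, and $E$ is toric. Such divisors correspond to lattice points in a bounded set.

(2) Choose a smooth projective toric variety $W$ on which all prime divisors of $V'$ appear. The pull-back to $W$ of an ample divisor on $V'$ has the same section ring. It is linearly equivalent to an invariant divisor, so this ring is toric.

(3) The divisor $K_{V'}+\Gamma-g^*(K_V+B)$ is $g$-nef and has push-forward $-B$. By the negativity lemma it is anti-effective, which is the stated inequality. Now apply (1) and (2).
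\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We may assume that $\cX$ is normal. Apply the notation above to $V=X_0$, and choose a rational $\epsilon\in(0,1)$ smaller than all log discrepancies $a(E)$.

Take a log resolution of $(\cX,X_0)$ that is an isomorphism over the smooth locus of $\cX\to C$. Let $S$ be the strict transform of $X_0$ and let $E$ be the reduced exceptional divisor. The boundary $S+(1-\epsilon)E$ is plt. After perturbing by a small relatively ample divisor, it is $\QQ$-linearly equivalent over $\cX$ to a klt boundary. So its relative canonical model $\cY\to\cX$ exists \cite{BCHM10}. We keep the names $S$ and $E$ on $\cY$, and shrink $C$ so that every component of $E$ meets $Y_0$. The pair $(\cY,S+(1-\epsilon)E)$ is plt, so $S$ is normal and $\cY$ is Cohen--Macaulay.

By adjunction $K_S+\Gamma$ is ample over $X_0$, where the different $\Gamma$ is effective. It lies over the singular locus of $X_0$, so it is exceptional.

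Suppose that $E\ne0$. We claim that $E$ contains a prime divisor $D$ of $S$. The fibre $Y_0$ is connected and Cohen--Macaulay, hence connected in codimension one. This proves the claim if $Y_0$ is reducible. Otherwise $S=Y_0$ is Cartier and meets $E$, and the claim is clear. The coefficient of $D$ in $\Gamma$ is at least $1-\epsilon$. Lemma~\ref{lem:toriccriterion}(3) gives $a(D)\le\epsilon$, a contradiction.

Thus $E=0$, the morphism $\cY\to\cX$ is small, and $Y_0=S$. The remaining assertions follow from Lemma~\ref{lem:toriccriterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(1)]
Let $\cB\subseteq\cX\to C$ be the deformation, and let $\cI$ be the ideal sheaf of $\cB$. Since $\cB$ is flat over $C$, we have $\cI|_{X_0}=\cO(-\partial X_0)\simeq\omega_{X_0}$. So $\cI$ is maximal Cohen--Macaulay near $X_0$. Its dual $\mathcal{H}om(\cI,\omega_\cX)$ restricts to $\mathcal{H}om(\omega_{X_0},\omega_{X_0})=\cO_{X_0}$ \cite[\S3.3]{BH93}. This dual is therefore a line bundle near $X_0$. It is trivial over a neighbourhood of $0$, because $\rH^1(\cO_{X_0})=0$. By biduality $\cI\simeq\omega_\cX$ there.

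Hence the generic fibre has an effective anticanonical divisor. Its closure restricts to an anticanonical divisor on every normal fibre.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
Replace the polarisation by a power. The test configuration is then given by an embedding of $X$ in $\PP(\rH^0(X_0,L_0))$ and a one-parameter subgroup $\lambda$ of $\Aut(X_0,L_0)$, under which $X$ tends to $X_0$. After conjugating, $\lambda$ lies in the maximal torus that defines the toric structure.

Decompose the Hilbert point of $X$ into weight vectors for this torus. Its leading part for $\lambda$ is the Hilbert point of $X_0$, which is a single weight vector. So every rational direction close to $\lambda$ gives the same limit. We may thus assume that the image of $\lambda$ in the lattice of $X_0$ lies in no hyperplane spanned by rays from the finite set of Theorem~\ref{thm:small}.

The modification $\cY\to\cX$ in that theorem is $\Proj\bigoplus_k\cO_\cX(kK_\cX)$, so it is $\GG_m$-equivariant. By our choice, both $\lambda$ and $-\lambda$ lie in the interiors of maximal cones of the fan of $Y_0$. So there is a fixed point $p\in Y_0$ at which all weights of the cotangent space of $Y_0$ have the same sign as the weight of the parameter $t$. Say that they are positive.

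By Sumihiro's theorem, $p$ has an invariant affine neighbourhood $\Spec A$ in $\cY$. The ring $A$ is a domain, and all cotangent weights at $p$ are positive. Hence $A$ is non-negatively graded with $A_0=\CC$. The function field of $\Proj A$ is $\CC(\cY)^{\GG_m}=\CC(X)$. Finally $\Spec A$ is klt, and the base of a klt cone with a good $\GG_m$-action is of Fano type \cite{Kol04}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(3)]
We may assume that all fibres of $\cX\to C$ other than $X_0$ are smooth. Apply Theorem~\ref{thm:small} and then take a small $\QQ$-factorialisation. Neither step changes the smooth fibres. The central fibre is normal because the pair is plt, and it is toric by Lemma~\ref{lem:toriccriterion}(3). So we may assume that $\cX$ is $\QQ$-factorial and that $(\cX,X_0)$ is plt.

As in the proof of Theorem~\ref{thm:A}, $K\cdot L^{\dim X-1}<0$ on all fibres. Hence a $K_\cX$-minimal model program with scaling over $C$ ends with a Mori fibre space $\cX'\to\cZ$ \cite{BCHM10}. The fibres are numerically trivial over $C$. So none of them is contracted, and the discrepancies of the pairs $(\cX,X_c)$ do not decrease. By adjunction, the central fibre stays normal and the transform $X'$ of $X$ is canonical.

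The central fibre also stays toric. For a divisorial contraction this is Lemma~\ref{lem:toriccriterion}(2). For a flip, the normalisation of the contracted fibre is toric by (2), and the flipped fibre is toric by (3).

Suppose that $\dim\cZ>1$. Then $X'$ has a Fano fibration over a base of positive dimension. Resolving and running a relative minimal model program gives the first alternative.

Otherwise $\cX'\to C$ is a $\QQ$-Gorenstein family of Fano varieties. The sheaf $\cO(-K_{\cX'})$ is Cohen--Macaulay \cite[Corollary~5.25]{KM98}, so it restricts to $\cO(-K)$ on each fibre. By Kawamata--Viehweg vanishing, $h^0(-K)$ is constant. It is positive on the toric fibre.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
(1) Take a general conic bundle with discriminant of degree at least $19$. By Theorem~\ref{thm:B} it is birational to a smoothing of a Gorenstein toric threefold. The other assertions follow from \cite{Kol17} and from parts (1) and (2) of Theorem~\ref{thm:C}.

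(2) Let $V=X_{12,14}\subseteq\PP(2,3,4,5,6,7)$ be general. It is a terminal Fano threefold, hence rationally connected, and $-K_V=\cO_V(1)$ has no sections. By \cite{Oka14}, $V$ is the only Mori fibre space in its birational class.

Suppose that a smooth model of $V$ degenerates to a toric variety. By Theorem~\ref{thm:C}(3), $V$ is birational to a canonical variety $X'$ with $|-K_{X'}|\ne\emptyset$. An anticanonical divisor pulls back to a crepant $\QQ$-factorial terminalisation of $X'$. It then pushes forward along a minimal model program, which ends with $V$. So $|-K_V|\ne\emptyset$, a contradiction.
\end{proof}

\end{document}
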